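# The isoperimetric constant of a three-dimensional normed space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among three-dimensional normed spaces, with area and volume given by Hausdorff measure, Euclidean space alone has the largest isoperimetric constant. Equivalently, the volume of a centered convex body in $\mathbb E^3$ satisfies an affine invariant upper bound in terms of its central sections, with equality exactly for ellipsoids. The corresponding statement is false in every dimension $n\ge5$. For $n=4$ we prove it near the ellipsoids.

In [B1] and [B2], Busemann solved the isoperimetric problem in a finite-dimensional normed space. Let the unit ball be a convex body $K\subset\mathbb E^n$ that is centered, meaning $K=-K$. Write $|\cdot|$ for volume of the appropriate dimension, $\kappa_n$ for the volume of the Euclidean unit ball $B$, and $v(C)=|C|/\kappa_n$. Busemann showed that
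$$h(u)=\frac{\kappa_{n-1}}{|K\cap u^\perp|},\qquad u\in S^{n-1},$$
is the support function of a convex body $J_K$, the *isoperimetrix*.

The Hausdorff measures of the norm give a convex body $C$ the volume $V(C)=|C|/v(K)$ and the surface area $A(C)=\int h\,dS_C$, where $S_C$ is the Euclidean surface area measure of $C$. Minkowski's first inequality therefore yields
$$\frac{A(C)^n}{V(C)^{n-1}}\ \ge\ n^n\kappa_n\,\Phi(K),\qquad \Phi(K)=v(K)^{n-1}v(J_K),$$
with equality for $C=J_K$. In particular, $\Phi$ is invariant under nonsingular linear maps, and it equals $1$ for ellipsoids. Is the Euclidean isoperimetric constant the largest possible? That is, must
$$\Phi(K)\le 1,\tag{1}$$
with equality only for ellipsoids?

The question belongs to the circle of problems that Busemann and Petty [BP] drew from Minkowskian geometry; see Thompson's book [T] for background. In the plane, $J_K$ is a rotated copy of the polar of $K$, and (1) is the Blaschke–Santaló inequality. In general, $J_K$ is a multiple of the polar of the intersection body $IK$ of Lutwak [L]. To deduce (1) from the Blaschke–Santaló inequality one would need a lower bound for $|IK|$ that is sharp for ellipsoids, whereas Busemann's intersection inequality [B3] says that ellipsoids give the maximum.

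Some information comes from the first Busemann–Petty problem. If $J_K\supset B$, then no central section of $K$ is larger than those of $B$, and (1) would force $|K|\le|B|$. The examples of Ball [Ba1] and Giannopoulos [Gi] thus disprove (1) for $n\ge7$. For $n=3$, Gardner's theorem [G] gives (1) with $J_K$ replaced by any centered ellipsoid inside it. With Ball's volume ratio theorem [Ba2] this yields $\Phi\le6/\pi$, and we know of no better earlier bound. Two other questions about the isoperimetrix and Busemann area, the fifth and seventh in [BP], are the subject of the recent preprints [P5] and [P7].

We shall prove (1) for $n=3$, with its equality condition, and disprove it for every $n\ge5$. For $n=4$ we obtain only a local result, and the global question in that dimension remains open.

We need some standard facts on spherical harmonics and mixed volumes, for which see [Gr] and [S]. Let $\langle g\rangle$ denote the mean of a function $g$ over $S^{n-1}$, let $\|g\|^2=\langle |g|^2\rangle$, and let $g_m$ be the harmonic component of $g$ of degree $m$. If $g$ is Lipschitz, its spherical gradient satisfies
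$$\|\nabla g\|^2=\sum_m m(m+n-2)\|g_m\|^2 .$$
We normalize the spherical Radon transform so that $Rg(u)$ is the mean of $g$ over $S^{n-1}\cap u^\perp$. It fixes constants and multiplies harmonics of even degree $m\ge2$ by
$$r_m=(-1)^{m/2}\,\frac{1\cdot3\cdots(m-1)}{(n-1)(n+1)\cdots(n+m-3)} .$$
If $\rho$ is the radial function of $K$, we put
$$q=\rho^{\,n-1},\qquad f=Rq .$$
By polar coordinates, the support function of $J_K$ is $h=1/f$. All these functions are even, positive and Lipschitz.

Let $V_j$ be the mixed volume of $j$ copies of $J_K$ and $n-j$ copies of $B$, divided by $\kappa_n$. Then
$$V_1=\langle h\rangle,\qquad V_2=\|h\|^2-\frac{\|\nabla h\|^2}{n-1},\qquad V_n=v(J_K).$$
The Aleksandrov–Fenchel inequalities $V_j^2\ge V_{j-1}V_{j+1}$ give
$$v(J_K)\le V_2^{\,n-1}/V_1^{\,n-2}.\tag{2}$$

The plan is as follows. We normalize $K$ so that $q-1$ has no harmonics of degree less than four. The excess volume of $K$ is then at most a multiple of $\|q-1\|^2$, while (2) shows that $J_K$ loses volume in proportion to an energy of $h$. We compare the two by inverting $R$. The nonlinear relation $h=1/f$ is controlled by the Brunn–Minkowski theorem, applied to parallel sections of $K$.

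Several ingredients have precedents. Inversion of $R$ was used to estimate volumes in $\mathbb E^3$ by Bourgain [Bo] and Gardner [G], and [P5] also studies sections and polarity by spherical harmonics. Our normalization is an extremal position of the kind considered in [GM] and [BR]. The two moment bounds in the proof of Lemma 2 are known inequalities of Hensley's type [H], [F]; we include the short argument.

**Theorem 1.** *If $K$ is a centered convex body in $\mathbb E^3$, then*
$$|K|^2\,|J_K|\le\left(\frac{4\pi}{3}\right)^3,$$
*with equality if and only if $K$ is an ellipsoid. Consequently, a three-dimensional normed space satisfies $A(C)^3\ge36\pi V(C)^2$ for all convex bodies $C$ if and only if it is Euclidean.*

Until this is proved we take $n=3$, so that $q=\rho^2$, and we write $v=v(K)=\langle q^{3/2}\rangle$.

**Lemma 1.** *After a nonsingular linear transformation of $K$,*
$$\langle q\rangle=1,\qquad q_2=0,\qquad 1\le v<1.117 .$$

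*Proof.* We have $2\pi\langle q\rangle=\int_K|x|^{-1}dx$. The function $T\mapsto\int_{TK}|x|^{-1}dx$ is continuous on $SL(3)$ and tends to zero at infinity. Indeed, as $T\to\infty$ the body $TK$ lies in a slab whose width tends to zero. The part of the integral over $|x|\le N$ therefore tends to zero for each $N$, while the rest is at most $|K|/N$.

Replace $K$ by an image for which the integral is maximal. Differentiating along $e^{tM}$, with $M$ symmetric and traceless, gives $\int_K(x\cdot Mx)|x|^{-3}dx=0$. In polar coordinates this says that $q_2=0$.

Our choice minimizes the dilation invariant ratio $v^2/\langle q\rangle^3$ over all linear images of $K$. By John's theorem, some image has $1\le q\le3$. On this interval, convexity gives $q^{3/2}\le 2.1q-1.1$. The minimal ratio is therefore at most
$$\max_{1\le y\le3}\frac{(2.1y-1.1)^2}{y^3}=\frac{343}{275}<1.117^2,$$
where the maximum is attained at $y=11/7$. Finally, dilate $K$ so that $\langle q\rangle=1$. Jensen's inequality gives $v\ge1$. ∎

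We keep $K$ in this position and set
$$a=\sqrt{2v^3},\qquad \sigma=\|q-1\| .$$
Thus $\sqrt2\le a<1.67$, and $\sigma=0$ only when $K=B$.

**Lemma 2.** *We have*
$$q\ge\frac3{5v},\qquad \frac12<f\le a,\qquad \|\nabla\log\rho\|^2\le\frac{5v-3}{3}.$$

*Proof.* Fix $u\in S^2$, and let $F(t)=|K\cap(u^\perp+tu)|$, with support $[-b,b]$. By the Brunn–Minkowski theorem, the Schwarz symmetral of $K$ about the axis $u$ is convex; that is, $\sqrt F$ is concave on $[-b,b]$. Put $I=\int t^2F(t)\,dt$. We claim that
$$I\le\frac{b^2}{3}|K|,\qquad F(0)^2I\le\frac9{40}|K|^3.\tag{3}$$

The first inequality holds because $F$ is even and decreasing on $[0,b]$. For the second, compare the symmetral with the double cone whose section function is
$$F_*(t)=F(0)(1-|t|/c)_+^2,\qquad c=\frac{3|K|}{2F(0)} .$$
The two functions have the same integral and the same value at $0$. Concavity of $\sqrt F$ shows that $c\ge b$. It also gives a $t_0\ge0$ such that $F\ge F_*$ on $[0,t_0)$ and $F\le F_*$ on $(t_0,\infty)$. Hence $\int(t^2-t_0^2)(F-F_*)\,dt\le0$, so $I\le c^2|K|/10$. This proves (3).

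Since $q_2=0$, the mean of $q$ with respect to the probability density $3(u\cdot\theta)^2$ is $1$. By Jensen's inequality,
$$I=\frac{4\pi}{15}\big\langle 3(u\cdot\theta)^2q(\theta)^{5/2}\big\rangle\ge\frac{4\pi}{15}.$$
Substituting this, $|K|=4\pi v/3$, and $F(0)=\pi f(u)$ into (3), we obtain
$$b^2\ge\frac3{5v},\qquad f(u)^2\le2v^3 .$$
As $u$ is arbitrary, $K$ contains the centered ball of radius $\sqrt{3/(5v)}$. Therefore $q\ge3/(5v)>1/2$, and also $f=Rq>1/2$.

For almost every $\theta$, the tangent plane to $K$ at $\rho(\theta)\theta$ has squared distance $q/(1+|\nabla\log\rho|^2)$ from the origin. This is at least $3/(5v)$, so $1+|\nabla\log\rho|^2\le5vq/3$. Taking means completes the proof. ∎

The next two lemmas compare the excess volume of $K$ and the energy of $h$ with the same quantity,
$$\Lambda=\frac9{64}\cdot\frac{17.5-3.2a}{a^2}\,\sigma^2 .$$

**Lemma 3.** *If $\sigma>0$, then $2(v-1)/v<\Lambda$.*

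*Proof.* Put $\xi=\|\rho-1\|/\sigma$. Since $q-1=(\rho-1)(\rho+1)$,
$$0<\xi\le(1+\min\rho)^{-1}<1.\tag{4}$$
Take means in the identity
$$\rho^3-1-\tfrac32(q-1)=(\rho-1)(q-1)-\tfrac12(\rho-1)^2 .$$
The Cauchy–Schwarz inequality gives
$$v-1\le\xi(1-\xi/2)\,\sigma^2.\tag{5}$$

We also have $(\rho^2-1)\log\rho\ge2(\rho-1)^2$, because the logarithmic mean of $1$ and $\rho$ is at most their arithmetic mean. The function $q-1$ contains only degrees $m\ge4$, for which $m(m+1)\ge20$. Hence
$$2\xi^2\sigma^2\le\langle(q-1)\log\rho\rangle\le\frac{\sigma}{\sqrt{20}}\,\|\nabla\log\rho\| .$$
By Lemma 2, $\sigma^2\le(5v-3)/(240\xi^4)$. Together with (5), this gives
$$\frac{1-\xi/2}{\xi^3}\ge\frac{240(v-1)}{5v-3}.\tag{6}$$

In view of (5) and $a^2=2v^3$, it is enough to show that
$$\xi(1-\xi/2)<\Psi(v):=\frac9{256}\cdot\frac{17.5-3.2\sqrt{2v^3}}{v^2}.$$
The left side increases with $\xi$, and $\Psi$ decreases on $[1,1.117]$.

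If $v\le1.04$, Lemma 2 gives $\min\rho>3/4$, so $\xi<4/7$ by (4). For larger $v$ we use (6), whose left side decreases with $\xi$ and whose right side increases with $v$. In each later row of the table, the bound for $\xi$ follows from (6) at the left endpoint. In every row, the bound for $\Psi$ follows by evaluating it at the right endpoint.

| range of $v$ | $\xi$ is at most | $\xi(1-\xi/2)$ is less than | $\Psi(v)$ exceeds |
|---|---|---|---|
| $[1,\ 1.04]$ | $4/7$ | $0.409$ | $0.412$ |
| $[1.04,\ 1.05]$ | $0.55$ | $0.399$ | $0.402$ |
| $[1.05,\ 1.06]$ | $0.52$ | $0.385$ | $0.392$ |
| $[1.06,\ 1.08]$ | $0.495$ | $0.373$ | $0.374$ |
| $[1.08,\ 1.10]$ | $0.46$ | $0.355$ | $0.356$ |
| $[1.10,\ 1.117]$ | $0.435$ | $0.341$ | $0.342$ |

This proves the lemma. ∎

For an even Lipschitz function $g$ on $S^2$, define
$$\mathcal E(g)=\sum_{m\ge2}\mu_m\|g_m\|^2,\qquad \mu_m=m(m+1)-2 .$$
Then $\mathcal E(g)\ge\frac23\|\nabla g\|^2$. Put $\varepsilon=\langle h\rangle-1$.

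**Lemma 4.** *We have $0\le\varepsilon<1$, and*
$$\mathcal E(h)\ge\frac{18}{a}\,\varepsilon,\qquad \mathcal E(h)\ge3.2\,\varepsilon+\Lambda .$$

*Proof.* The function $\varphi=f-1$ contains only even degrees $m\ge4$. Set
$$S=\|\varphi\|^2,\qquad G=\|\nabla\varphi\|^2,\qquad P=\sum_{m\ge4}\frac{\|\varphi_m\|^2}{\mu_m},\qquad w=\frac{18}{a}\sum_{m\ge4}\frac{\varphi_m}{\mu_m}.$$
Then $18P\le S$ and $G\ge20S$. Since $h=1/f$ and $\langle f\rangle=1$,
$$\varepsilon=-\langle h\varphi\rangle=\langle\varphi^2/f\rangle\ge S/a.\tag{7}$$
Also $\varepsilon<1$, because $h<2$. Expanding the quadratic form $\mathcal E(h+w)$ gives
$$\mathcal E(h)=\frac{36}{a}\,\varepsilon-\frac{324}{a^2}\,P+\mathcal E(h+w).\tag{8}$$
As $18P\le S\le a\varepsilon$, the first of the two energy bounds follows.

For the second we estimate the last term of (8), using the test function $g=(f^3-1)/3$. From $\nabla g=f^2\nabla\varphi$, $\nabla h=-f^{-2}\nabla\varphi$, and $f\le a$, we obtain
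$$\langle\nabla h\cdot\nabla g\rangle=-G,\qquad \|\nabla g\|^2\le a^4G,\qquad \|g\|\le\frac{a^2+a+1}{3}\sqrt S .$$
Since $m(m+1)/\mu_m\le10/9$ for $m\ge4$,
$$\langle\nabla w\cdot\nabla g\rangle\le\frac{20}{a}\sqrt S\,\|g\|\le\frac{20}{3}\Big(a+1+\frac1a\Big)S\le21.8\,S .$$
Now expand $\|\nabla(h+w+\beta g)\|^2\ge0$ with $\beta=0.22/a^4$. This gives
$$a^4\|\nabla(h+w)\|^2\ge0.44(G-21.8S)-0.0484\,G=0.3916\,G-9.592\,S .$$
Because $2/(3a^2)>0.238$, it follows that
$$a^2\mathcal E(h+w)\ge0.238\,a^4\|\nabla(h+w)\|^2\ge0.093(G-20S)-0.5\,S .$$

Insert this in (8) and use (7), noting that $36/a>3.2$. We get
$$a^2\big(\mathcal E(h)-3.2\varepsilon\big)\ge18(2S-18P)-(3.2a+0.5)S+0.093(G-20S).$$
Here $S\le2S-18P$. Moreover, $0<17.5-3.2a<13$ and $13\cdot\frac{9}{1280}<0.093$. Therefore
$$a^2\big(\mathcal E(h)-3.2\varepsilon\big)\ge\frac9{64}(17.5-3.2a)\left[\frac{64}{9}(2S-18P)+\frac{G-20S}{20}\right].$$

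It remains to show that the bracket is at least $\sigma^2$. Inverting $R$ gives $\sigma^2=\sum_{m\ge4} r_m^{-2}\|\varphi_m\|^2$, so it suffices to prove that
$$r_m^{-2}\le\frac{128}{9}-\frac{128}{\mu_m}+\frac{\mu_m-18}{20}\qquad(m=4,6,8,\dots).\tag{9}$$
For $m=4$, both sides equal $64/9$. The sequence $r_m^{-2}/(2m+1)$ decreases, since $|r_m/r_{m+2}|=(m+2)/(m+1)$ and
$$(m+2)^2(2m+1)=(m+1)^2(2m+5)-1 .$$
Thus $r_m^{-2}\le\frac{128}{81}x<1.581x$, where $x=m+\frac12$. As $\mu_m=x^2-\frac94$, the right side of (9) exceeds $1.581x$ by at least
$$\frac{(x-15.81)^2}{20}+0.7-\frac{128}{\mu_m}.$$
For $m\ge14$ this is positive, because $\mu_m\ge208$. For $m=6,8,10,12$ it exceeds $1.8$, $1.5$, $0.9$, $0.4$, respectively. This proves (9) and the lemma. ∎

*Proof of Theorem 1.* Suppose that $K$ is not an ellipsoid, and place it as in Lemma 1. Then $\sigma>0$. We have
$$V_1=1+\varepsilon,\qquad V_2=(1+\varepsilon)^2-\tfrac12\mathcal E(h)>0 .$$
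By (2), $\Phi(K)\le v^2V_2^2/V_1$. To conclude that $\Phi(K)<1$, it is therefore enough to prove
$$\mathcal E(h)>2(1+\varepsilon)^2-\frac{2\sqrt{1+\varepsilon}}{v}.$$
Now $\sqrt{1+\varepsilon}\ge1+\varepsilon/2-\varepsilon^2/8$ and $0.89<1/v\le1$. Hence the right side is at most
$$\frac{2(v-1)}{v}+(3.11+2.25\,\varepsilon)\,\varepsilon.\tag{10}$$

If $\varepsilon\le0.04$, Lemma 3 shows that (10) is less than $\Lambda+3.2\varepsilon$. By Lemma 4, this is at most $\mathcal E(h)$.

If $0.04<\varepsilon<1$, then $2(v-1)/v<0.21<5.3\varepsilon$, so (10) is less than $10.7\varepsilon$. Lemma 4 gives $\mathcal E(h)\ge18\varepsilon/1.67>10.7\varepsilon$.

In both cases $\Phi(K)<1$. Since $\Phi=1$ for ellipsoids, and the least value of $A(C)^3/V(C)^2$ is $36\pi\Phi(K)$, the theorem follows. ∎

We turn to higher dimensions. The local behavior changes between $n=4$ and $n=5$, just where the answer to the first Busemann–Petty problem changes.

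**Theorem 2.** *If $n=4$, then $\Phi(K)<1$ for every centered convex body $K$ that is sufficiently close to $B$ in the Banach–Mazur distance and is not an ellipsoid. If $n\ge5$, there are smooth centered convex bodies arbitrarily close to $B$ with $\Phi(K)>1$.*

*Proof.* Let $n=4$. Consider a sequence of centered bodies, none an ellipsoid, that tends to $B$ in the Banach–Mazur distance. We may assume that it tends to $B$ in the Hausdorff metric.

As in Lemma 1, maximize $\int_{TK}|x|^{-1}dx$ over $T\in SL(4)$, and then dilate so that $\langle q\rangle=1$ and $q_2=0$. The decay at infinity in that argument is uniform along the sequence, so the maximizing maps stay in a compact set. Their limit points are maximizers for $B$. These are orthogonal, since $B$ uniquely maximizes $\int_C|x|^{-1}dx$ among convex bodies $C$ of its volume. Hence $q\to1$ and $f\to1$ uniformly.

Put $S=\|f-1\|^2$ and $G=\|\nabla f\|^2$. Then $0<24S\le G$. Since $r_m^{-2}=(m+1)^2=m(m+2)+1$, we have $\|q-1\|^2=G+S$. Taylor's formula gives
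$$3\log v(K)=3\log\langle q^{4/3}\rangle=\tfrac23(G+S)+o(G).$$
Also $V_1=1+S+o(S)$ and $V_2=V_1^2-E/3$, where
$$E=\|\nabla h\|^2-3\|h-V_1\|^2=G-3S+o(G).$$
By (2),
$$\log v(J_K)\le4\log V_1-E/V_1^2=7S-G+o(G).$$
Adding the two estimates, we obtain
$$\log\Phi(K)\le\frac{23S-G}{3}+o(G)\le-\frac{G}{72}+o(G),$$
which is eventually negative.

Now let $n\ge5$, and let $Y$ be a spherical harmonic of even degree $m\ge2$ with $\|Y\|=1$. For small $t$, the formula $q=1+tY$ defines a smooth centered convex body $K_t$, and
$$v(K_t)^{n-1}=1+\frac{n\,t^2}{2(n-1)}+O(t^3).$$
Its isoperimetrix has support function $1+\psi$, where $\psi=-tr_mY+t^2r_m^2Y^2+O(t^3)$ in $C^2$. By multilinearity of mixed volumes,
$$v(J_{K_t})=1+n\langle\psi\rangle+\frac n2\big((n-1)\|\psi\|^2-\|\nabla\psi\|^2\big)+O(t^3).$$
It follows that
$$\Phi(K_t)=1+\frac{nt^2}{2}\left[\frac1{n-1}-r_m^2\big(m(m+n-2)-n-1\big)\right]+O(t^3).$$
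Stirling's formula gives $r_m^2=O(m^{2-n})$. As $n\ge5$, the bracket is positive for large $m$. Fix such an $m$ and take $t\ne0$ small. ∎
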